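\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\zero}{\mathsf Z}
\newcommand{\even}{\mathsf E}
\newcommand{\ten}{\mathbf{10}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Subgroup growth of finitely presented groups]
{Subgroup growth of finitely presented groups:\\ beyond the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20E07, 20F05; Secondary 20D06, 20E18}

\begin{abstract}
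For every nondecreasing, efficiently computable function $g$ with
$\log n\le g(n)\le n^{1-\varepsilon}$ there is a finitely presented group of
subgroup growth type $n^{g(n)}$. In particular, $2^{n^\gamma}$ is such a type
for every rational $\gamma$ with $1/2<\gamma<1$. We determine exactly which real
numbers are subgroup growth exponents of finitely presented groups. The
profinite completions of our groups are Cartesian products of double covers of
alternating groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$ in a finitely
generated group $\Gamma$. The group has \emph{growth type} $f$ if
$\log s_n(\Gamma)$ is $O(\log f(n))$ but not $o(\log f(n))$. Segal \cite{Se} and
Pyber \cite{Py2} showed that essentially every function between $n$ and $n^n$ is
the growth type of a finitely generated group. Their constructions start from a
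freely chosen infinite sequence of finite simple groups, and do not yield finite
presentations. This paper concerns the problem, raised by Lubotzky and Segal
\cite{LS}, of finding the growth types of \emph{finitely presented} groups.

The published finitely presented examples known to us have the following types:
polynomial; $n^{\log n/\log\log n}$ and $n^{\log n}$, for arithmetic groups
\cite{Lu,ANS}; $2^{n^{1/d}}$ with $d\ge2$ an integer, for the metabelian groups
of Segal and Shalev \cite{SS}; and $n^n$, as for free groups.

There is a reason why the subexponential examples stop at $2^{\sqrt n}$. One
obtains $2^k$ subgroups from $k$ independent choices. To prevent these choices
from producing many more subgroups, one makes them commute, and this appears to
cost about $k^2$ relations. But a subgroup of index $n$ is defined by $O(n)$
relations. For soluble groups the obstruction is real: by means of the
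Golod--Shafarevich inequality, it is shown in \cite{SS} that a finitely presented
soluble group has at most $2^{O(\sqrt n)}$ subnormal subgroups of index $n$.

Our main result is that finitely presented groups in general are subject to no
such barrier. Call a function $\N\to\N$ \emph{efficient} if a Turing machine
computes its value at $n$, in binary notation, in time $n^{o(1)}$. All logarithms
have base $2$.

\begin{thmA}
Let $\varepsilon>0$, and let $g$ be a nondecreasing efficient function such that
$\log n\le g(n)\le n^{1-\varepsilon}$ for all large $n$. Then there is a finitely
presented group of growth type $n^{g(n)}$.
\end{thmA}

Some restriction on $g$ is unavoidable, since there are only countably many
finitely presented groups. On a coarser scale we obtain a complete answer. Define
the \emph{subgroup growth exponent} of $\Gamma$ to be
$$\gamma(\Gamma)=\limsup_{n\to\infty}\frac{\log\log(1+s_n(\Gamma))}{\log n}.$$

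\begin{corB}
A real number is the subgroup growth exponent of a finitely presented group if
and only if it lies in $[0,1]$ and is the upper limit of a computable sequence of
rational numbers.
\end{corB}

Pyber's groups have profinite completion $\widehat\Z\times\prod A_N^{M(N)}$, and
Kassabov and Nikolov \cite{KN} proved that every finitely generated Cartesian
product of alternating groups is the profinite completion of a finitely generated
group. We deduce Theorem~A from a finitely presented counterpart of these
results. Write $2.A_N$ for the double cover of $A_N$.

\begin{thmC}
For each $\varepsilon>0$ there is an integer $D$ with the following property. If
$k\ge0$ is efficient and $k(n)\le n^{1-\varepsilon}$ for all large $n$, then there
is a finitely presented group $\Gamma$ such that
$$\widehat\Gamma\cong\prod_N(2.A_N)^{2^{k(N)}},$$
where $N$ runs through the integers $10L^D$ with $L$ odd and sufficiently large.
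\end{thmC}

The case $k=0$ gives information at the other end of the spectrum. A finitely
generated linear group has growth that is either polynomial or at least
$n^{\log n/\log\log n}$ \cite{Lu}. Lubotzky, Pyber and Shalev \cite{LPS} found a
finitely generated group inside this gap, and its growth type can be attained
with a finite presentation:

\begin{corD}
There is a finitely presented group of growth type $n^{\log n/(\log\log n)^2}$.
\end{corD}

Our starting point is the method used by Guralnick, Kantor, Kassabov and Lubotzky
\cite[Section~3]{GKKL} to present a single alternating group with few relations.
They adjoin a $3$-cycle to a $2$-transitive group, make it commute with a point
stabilizer, and impose one relation on one pair of its conjugates. Transitivity
then supplies the whole of Carmichael's presentation. In Section~\ref{s:pres} we
do this for infinitely many degrees at once, using the action of the integral
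affine group on $(\Z/L)^D$ for all odd $L$. Transitivity on pairs of points is
replaced by transitivity on pairs of transverse hyperplanes.

The square root barrier is broken in Section~\ref{s:commute}, where $k$ choices
are made to commute by means of only $k^{1+\varepsilon}$ local conditions. This
rests on playing the primes $2$ and $3$ against each other; coprime orders are
also used in \cite{GKKL} to make one relation do the work of two. Subgroups are
counted in Section~\ref{s:count}. Section~\ref{s:remarks} indicates the growth
types that our method does not reach.

\section{Preliminaries}\label{s:prelim}

\noindent{\bf Alternating groups.}
Groups act on the left. We use Carmichael's presentation \cite{Ca}
\begin{equation}\label{carm}
A_{n+2}=\langle z_1,\dots,z_n\mid z_i^3=(z_iz_j)^2=1\text{ for }i\ne j\rangle,
\end{equation}
in which $z_i$ is the $3$-cycle $(i,n+1,n+2)$. We also use the fact that a set of
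$3$-cycles whose supports form a connected hypergraph generates the alternating
group on the union of these supports.

For $N\ge8$ the group $2.A_N$ is perfect and has trivial Schur multiplier. The
same holds for finite direct products of these groups. A homomorphism from a
perfect group with trivial multiplier lifts uniquely through any central
extension.

Throughout, $S=2.A_{10}$, acting on $\ten=\{1,\dots,10\}$. For a $5$-subset $I$
of $\ten$, let $S_I\cong\mathrm{SL}(2,5)$ be the preimage of $\Alt(I)$ and let
$I'$ be the complement of $I$. The groups $S_I$ are perfect and conjugate, and
they generate $S$. Since $[S_I,S_{I'}]$ is central and $S_I$ is perfect,
$[S_I,S_{I'}]=1$.

\smallskip
\noindent{\bf Partial Boolean algebras.}
Following Kochen and Specker \cite{KS}, a \emph{partial Boolean algebra} is a set
with elements $0$ and $1$, a complement operation, a reflexive symmetric relation
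$\sim$ called \emph{compatibility}, and operations $\wedge,\vee$ defined on
compatible pairs. The axiom is that any finite set of pairwise compatible
elements is contained in a set of pairwise compatible elements that forms a
Boolean algebra under these operations.

A \emph{variable} with values in a finite set $X$ is a family, indexed by $X$, of
pairwise compatible disjoint elements with join $1$. A single element is regarded
as a variable with values in $\{0,1\}$. Two variables are compatible if all their
members are. Functions of pairwise compatible variables, such as sums, are
defined in the obvious way, and the axiom gives the following rule:
\begin{equation}\label{closure}
\parbox{.82\textwidth}{\em a variable that is compatible with each of the
pairwise compatible variables $u_1,\dots,u_m$ is compatible with every function
of them.}
\end{equation}

\smallskip
\noindent{\bf Specifications.}
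Let $D\ge3$ and $T=\Z^D\rtimes\GL(D,\Z)$. Consider a finite set of relation
symbols, each having an arity $r$ with $1\le r<D$, and including a unary symbol
$\zero$. A \emph{basic formula} is an expression
$R(\ell)=R(\ell_1(x),\dots,\ell_r(x))$, where $x=(x_1,\dots,x_D)$ and
$\ell_1,\dots,\ell_r$ are the first $r$ coordinate functions of some element of
$T$. A \emph{specification of width $D$} is a propositional combination $\varphi$
of finitely many basic formulas.

Let $L$ be an odd positive integer. An \emph{$L$-solution} of $\varphi$ in a
partial Boolean algebra assigns an element $R[y]$ to each symbol $R$ and each
$y\in(\Z/L)^r$, in such a way that
\begin{itemize}
\item $\zero[0]=1$, and $\zero[y]=0$ for $y\neq0$; and
\item for every $x\in(\Z/L)^D$, the values $R[\ell(x)]$ of the basic formulas
occurring in $\varphi$ are pairwise compatible and give $\varphi$ the value $1$.
\end{itemize}
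An \emph{$L$-model} is an $L$-solution in $\{0,1\}$. We call $\varphi$
\emph{classical} if, in each of its solutions, \emph{all} of the elements $R[y]$
are pairwise compatible.

\section{Products of alternating groups}\label{s:pres}

In this section we prove the following general result.

\begin{theorem}\label{realize}
Let $\varphi$ be a classical specification of width $D$, and let $M(L)$ be the
number of its $L$-models. Then there is a finitely presented group $\Gamma$ with
$$\widehat\Gamma\cong\prod_{L\ \mathrm{odd}}(2.A_{10L^D})^{M(L)}.$$
\end{theorem}

We may assume that $\varphi$ has a model. We add to $\varphi$ a new unary symbol
$\even$ and the clauses
\begin{equation}\label{parity}
\zero(x_1)\to\even(x_1),\qquad
\neg\zero(x_1+1)\to\bigl(\even(x_1+1)\leftrightarrow\neg\even(x_1)\bigr).
\end{equation}
In any solution these force $\even[y]=1$ for $y=0,2,\dots,L-1$ and $\even[y]=0$
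otherwise. Hence $\varphi$ remains classical and $M(L)$ is unchanged.

\subsection{The presentation}
Write $a^v\in T$ for translation by $v\in\Z^D$, and $a_1,\dots,a_D$ for the
translations by the standard basis vectors. Let
$$F=\langle T,c\mid c^2=1,\ ca_1c=a_2^2,\ ca_ic=a_i\text{ for }i\ge3\rangle,
\qquad F_0=\langle\GL(D,\Z),c\rangle\le F.$$
Then $F$ is finitely presented and has finite abelianization. It acts on
$(\Z/L)^D$ for every odd $L$, with $c(x)=(x_2/2,2x_1,x_3,\dots,x_D)$, and $F_0$
fixes $0$. Since $a_1$ is conjugate to its square, the relations involving $c$
show that
\begin{equation}\label{odd}
\parbox{.82\textwidth}{\em in any finite quotient of $F$ the translations form a
normal subgroup of odd order, which is supplemented by the image of $F_0$.}
\end{equation}

In an $L$-model we regard each symbol $R$ as the set of those $x\in(\Z/L)^D$ for
which $R[x_1,\dots,x_r]=1$. This set is invariant under the finitely generated
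group $T_r$ of elements of $T$ that do not change the first $r$ coordinates. The
set on which a basic formula $R(\ell)$ holds is $w^{-1}R$, where $w\in T$ is any
element whose first coordinate functions are $\ell_1,\dots,\ell_r$.

Fix a finite set $W=W^{-1}\subset T$ containing the coordinate permutations,
generators of each $T_r$, and such an element $w$ for each basic formula in
$\varphi$. The \emph{pattern} of a point $x$ of a model is
$$\pi(x)=\{(w,R)\mid w\in W,\ x\in wR\}.$$
Let $\Pi$ be the finite set of patterns that occur in models. For
$Y\subseteq\Pi$, let $e_Y\colon S\to S^\Pi$ be the diagonal map into the factors
indexed by $Y$. We write $e_\pi$ if $Y=\{\pi\}$, and $e_{w,R}$ if $Y$ consists of
the patterns containing $(w,R)$; put $e_R=e_{1,R}$. The pattern of $x$ records
whether each $x_i$ is zero. We write $o$ for $e_Y$ when $Y$ consists of the
patterns in which they all are.

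Form $F^{10}\rtimes S$, with $S$ permuting the factors. For $f\in F$ let
$f^{(i)}$ be its copy in the $i$th factor, and let $\hat f=f^{(1)}\cdots f^{(10)}$.
Define a group $J$ as follows.

\smallskip
\noindent{\bf Generators:} the groups $F^{10}\rtimes S$ and $S^\Pi$.

\smallskip
\noindent{\bf Relations:}
\begin{enumerate}
\item $\sigma=e_\Pi(\sigma)$ for $\sigma\in S$.
\item $\hat w\,e_R(\sigma)\,\hat w^{-1}=e_{w,R}(\sigma)$ for $w\in W$,
$\sigma\in S$ and all $R$.
\item $[F^{(i)},S_I^\Pi]=1$ whenever $|I|=5$ and $i\notin I$.
\item $[F_0^{(1)},o(S)]=1$.
\end{enumerate}
\smallskip

Since $F$ and $F_0$ are finitely generated, $J$ is finitely presented. Let $J_0$
be the subgroup generated by the $F^{10}$-conjugates of $S^\Pi$. It is perfect
and normal. Killing $S$ identifies ten commuting copies of $F$, so $J/J_0$ is an
abelian quotient of $F$ and hence is finite. Thus \emph{$J_0$ is a finitely
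presented perfect group.}

Each $L$-model $\mathcal M$ gives an action of $J$ on $(\Z/L)^D\times\ten$. Here
$f^{(i)}$ acts as $f$ on the \emph{layer} $(\Z/L)^D\times\{i\}$ and fixes the
other layers pointwise, while $(\sigma_\pi)\in S^\Pi$ sends $(x,i)$ to
$(x,\sigma_{\pi(x)}i)$. Relations (1)--(4) are immediate. Among the
$F^{10}$-conjugates of elements of $o(S)$ we find all $3$-cycles whose points lie
in three different layers. Hence the action restricts to a surjection
$$\theta_{\mathcal M}\colon J_0\to\Alt\bigl((\Z/L)^D\times\ten\bigr).$$
Our task is to show that, up to central extensions, these account for all finite
quotients of $J_0$.

\subsection{Projections}
Until the end of Section~\ref{ss:glue} we fix a finite quotient $Q$ of $J$, and
use the same names for elements of $J$ and their images. Let
$\iota\colon S\to Q$ be the natural map. For $|I|=5$, let $K_I\le Q$ be generated
by $S_I^\Pi$ and the $F^{(i)}$ with $i\in I$. By (3),
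\begin{equation}\label{local}
[K_I,K_{I'}]=1.
\end{equation}

A \emph{projection} is a homomorphism $e\colon S\to Q$ such that
$$\iota(\rho)e(\sigma)\iota(\rho)^{-1}=e(\rho\sigma\rho^{-1})
\quad\text{and}\quad e(S_I)\le K_I$$
for all $\rho,\sigma\in S$ and all $I$. One should think of $S$ permuting the
layers over some set of points, as in the alternating full groups of \cite{Ne}.
The trivial homomorphism $0$ and the map $1=\iota$ are projections, as are all
the $e_Y$.

If $e$ is a projection then $\bar e(\sigma)=e(\sigma)^{-1}\iota(\sigma)$
centralizes $e(S)$, and it follows that $\bar e$ is a projection. Write
$e\perp e'$ if $e(S)$ and $e'(S)$ commute; in that case the pointwise product
$ee'$ is a projection. Write $e\le e'$ if $e\perp\overline{e'}$. A \emph{frame}
is a finite family $(e_\omega)_{\omega\in\Omega}$ of pairwise orthogonal
projections with product $\iota$. Two projections are \emph{compatible} if they
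are subproducts of one frame. Orthogonal projections $e,e'$ are compatible, as
the frame $(e,e',\overline{ee'})$ shows.

\begin{lemma}\label{pba}
\begin{itemize}
\item[(i)] If $e\le e'$ and $e'\perp e''$ then $e\perp e''$. The relation $\le$
is a partial order.
\item[(ii)] The projections form a partial Boolean algebra. If $e\sim e'$ then
$e\wedge e'$ is their greatest lower bound, and $(e\wedge e')(S)=[e(S),e'(S)]$.
Any set of pairwise compatible projections consists of subproducts of one frame.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The element $e'(\rho)$ centralizes $e''(S)$, and it acts on $e(S)$ as
$\iota(\rho)$ does. By \eqref{local}, $e(S_{I'})$ commutes with $e''(S_I)$.
Conjugating by all $e'(\rho)$, we find that $e(S)$ commutes with $e''(S_I)$. As
$I$ is arbitrary, $e\perp e''$. In particular $\le$ is transitive. If
$e\le e'\le e$, then
$e(\sigma)^{-1}e'(\sigma)=\bar e(\sigma)\overline{e'}(\sigma)^{-1}$ centralizes
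both $e(S)$ and $e'(S)$. Hence $e$ and $e'$ agree on commutators, and so are
equal.

(ii) Let $(e_\omega)_{\omega\in\Omega}$ be a frame, with subproducts $e_Y$ for
$Y\subseteq\Omega$. Then $\overline{e_Y}=e_{\Omega\setminus Y}$. By (i), a
projection lies below $e_Y$ if and only if it is orthogonal to every $e_\omega$
with $\omega\notin Y$. Thus $e_{Y\cap Y'}$ is the greatest lower bound of $e_Y$
and $e_{Y'}$, and the Boolean operations do not depend on the frame. Also
$[e_Y(\sigma),e_{Y'}(\rho)]=e_{Y\cap Y'}([\sigma,\rho])$, which gives the formula
for the image.

By induction, it remains to prove the following: if $\mathcal E$ is a set of
subproducts of the frame, and $w$ is compatible with each member of $\mathcal E$,
then $\mathcal E\cup\{w\}$ consists of subproducts of one frame. After merging
members of the frame, we may assume that each $e_\omega$ is a meet of members of
$\mathcal E$ and their complements.

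Let $U$ and $V$ be generated by the images of the projections below $w$ and below
$\bar w$, respectively. By (i), $[U,V]=1$. If $e\in\mathcal E$ then
$e=(e\wedge w)(e\wedge\bar w)$ has image in $UV$, and so does $\bar e$. Taking
commutators, we see that every $e_\omega$ has image in $UV$. The resulting
homomorphism $S^\Omega\to UV$ lifts through the central extension
$U\times V\to UV$. Let $(u_\omega,v_\omega)$ be the restriction of the lift to
the factor indexed by $\omega$. By the uniqueness of lifts on the diagonal,
$\prod u_\omega=w$ and $\prod v_\omega=\bar w$.

The homomorphisms $u_\omega,v_\omega$ have pairwise commuting images and product
$\iota$, so they satisfy the first condition for projections. They satisfy the
second because $u_\omega(S_I)=[e_\omega(S_I),w(S_I)]\le K_I$, and similarly for
$v_\omega$. Hence they form a frame, of which $w$ and all
$e_\omega=u_\omega v_\omega$ are subproducts.
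\end{proof}

The use of commutators to compute meets is familiar from Barrington's theorem
\cite{Ba}.

Each $\hat f$ centralizes $\iota(S)$ and normalizes every $K_I$. Hence $F$ acts
on the partial Boolean algebra of projections by
$(fe)(\sigma)=\hat fe(\sigma)\hat f^{-1}$. Let
$$\Fix(e)=\{f\in F\mid f^{(1)}\text{ centralizes }e(S)\}.$$
If $f\in\Fix(e)$ then, conjugating by $\iota(S)$, we see that every $f^{(i)}$
centralizes $e(S)$; in particular $fe=e$. Clearly $\Fix(fe)=f\Fix(e)f^{-1}$ for
all $f\in F$. Moreover,
\begin{equation}\label{fix}
\Fix(e)\le\Fix(e')\quad\text{if }e'\le e.
\end{equation}
For, if $f\in\Fix(e)$ and $1\notin I$, then $f^{(1)}$ centralizes $e'(S_I)$ by
\eqref{local}. Hence it centralizes the $e(S)$-conjugates of this group, and
these generate $e'(S)$.

\subsection{Using the affine group}
By (2), the projections $we_R=e_{w,R}$ with $w\in W$ are subproducts of the frame
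$(e_\pi)_{\pi\in\Pi}$. They are therefore pairwise compatible, and they satisfy
every Boolean identity that the sets $wR$ satisfy in all models. In particular
$T_r$ stabilizes $e_R$. Consequently each basic formula $R(\ell)$, whether or not
it occurs in $\varphi$, defines a projection $[R(\ell)]=w^{-1}e_R$, with $w\in T$
as before. We have $t^{-1}[R(\ell)]=[R(\ell\circ t)]$ for $t\in T$. The
projections of the basic formulas in $\varphi$ are pairwise compatible and give
$\varphi$ the value $1$.

Transitivity now provides infinitely many further relations:
\begin{equation}\label{transverse}
\parbox{.82\textwidth}{\em $[R(\ell_1,\dots,\ell_r)]\sim[\zero(m)]$ whenever
$\ell_1,\dots,\ell_r,m$ are distinct coordinate functions of one element of $T$.}
\end{equation}
Indeed, each such pair is a $T$-translate of the pair $e_R,[\zero(x_D)]$.

\begin{lemma}\label{orbit}
Let $p\le o$ be a projection. Then the stabilizer of $p$ in $F$ is $\Fix(p)$, and
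there is an odd $L$ such that $v\mapsto a^vp$ induces an isomorphism of $F$-sets
from $(\Z/L)^D$ onto the orbit of $p$.
\end{lemma}

\begin{proof}
The group $\Fix(p)$ contains the kernel of $F\cong F^{(1)}\to Q$. It also contains
$F_0$, by (4) and \eqref{fix}. Hence $\Lambda=\{v\mid a^vp=p\}$ is invariant
under $\GL(D,\Z)$. By \eqref{odd} it has odd index, so $\Lambda=L\Z^D$ with $L$
odd. Since $\Fix(p)$ is normal in the stabilizer of $p$, it contains
$[\Lambda,\GL(D,\Z)]=\Lambda$. Both assertions now follow from \eqref{odd} and
the relations of $F$.
\end{proof}

\begin{lemma}\label{points}
The $F$-translates of $o$ are compatible with one another and with all
$F$-translates of the $e_R$. Their join is $1$.
\end{lemma}

\begin{proof}
We have $o=\bigwedge_i[\zero(x_i)]$, and $\GL(D,\Z)$ stabilizes $o$. Using the
linear forms $m_D=x_D$ and $m_i=x_i+x_D$ for $i<D$, we obtain
$$a^vo=\bigwedge_{i=1}^D[\zero(m_i(x-v))].$$
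Since $R$ has arity less than $D$, each term on the right is compatible with
$e_R$ by \eqref{transverse}. Thus $e_R\sim a^vo$ by \eqref{closure}. By
Lemma~\ref{orbit} every translate of $o$ has the form $a^vo$, so that
$fe_R\sim f'o$ for all $f,f'\in F$. As $fo$ is a meet of translates of $e_\zero$,
also $fo\sim f'o$.

Let $u$ be the join of the translates of $o$. It is $F$-invariant and compatible
with every $fe_R$. For $0\le j\le D$ put
$y_j=\bar u\wedge\bigwedge_{i>j}[\zero(x_i)]$. Then $y_0=0$, and we need to show
that $y_D=0$.

Suppose that $y_{j-1}=0$. Since $a_j$ stabilizes $y_j$, we have
$y_j\wedge[\zero(x_j+1)]=a_j^{-1}y_{j-1}=0$. The projections $y_j$,
$[\zero(x_j+1)]$, $[\even(x_j)]$ and $[\even(x_j+1)]$ are pairwise compatible,
by \eqref{transverse} and a translate of \eqref{parity}. That translate of
\eqref{parity} now shows that $a_j$ interchanges
$$y_j\wedge[\even(x_j)]\quad\text{and}\quad y_j\wedge\overline{[\even(x_j)]}.$$
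But $a_j$ acts with odd order. Hence these two disjoint elements are equal, and
$y_j=0$.
\end{proof}

\begin{proposition}\label{frame}
There is an $F$-invariant frame of nonzero projections with the following
properties.
\begin{itemize}
\item[(i)] The stabilizer in $F$ of each member $\omega$ is $\Fix(\omega)$.
\item[(ii)] Each $F$-orbit on the frame can be identified with the $F$-set of
points of a model, in such a way that each $e_\pi$ is the product of all members
of the frame having pattern $\pi$.
\item[(iii)] Each $\omega(S)$ lies in the image of $J_0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal B_0$ be the Boolean algebra generated by the translates of $o$. By
Lemma~\ref{points}, its elements are compatible with every $fe_R$, and each
$F$-orbit of its atoms contains an atom $p\le o$. Fix such a $p$, and let $L$ be
as in Lemma~\ref{orbit}.

By \eqref{fix} the stabilizer of $p$ fixes every projection below $p$. Hence
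$p\wedge f^{-1}e_R$ depends only on the point $f(0)\in(\Z/L)^D$. Since $T_r$
stabilizes $e_R$, it depends only on the list $y$ of the first $r$ coordinates of
that point. Call it $R[y]$.

\emph{We claim that this is an $L$-solution of $\varphi$ in the partial Boolean
algebra of projections below $p$.} If $v=(y,\dots,y)$ then
$\zero[y]=p\wedge a^{-v}o$. This lies in $\mathcal B_0$, so it is $p$ if
$a^vp\le o$ and $0$ otherwise. In the first case $-1\in F_0$ stabilizes $a^vp$,
whence $v\equiv0\pmod L$. Thus $\zero$ has the required values. Next, for any $v$
we have $R[\ell(v)]=p\wedge a^{-v}[R(\ell)]$. So the values at $v$ of the basic
formulas in $\varphi$ are pairwise compatible and give $\varphi$ the value $p$.
This proves the claim.

Since $\varphi$ is classical, the projections $p\wedge fe_R$ are pairwise
compatible. By translation, the same holds with $p$ replaced by any atom of
$\mathcal B_0$. Projections below different atoms are orthogonal, by
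Lemma~\ref{pba}(i). Hence all of these projections lie in one Boolean algebra,
which contains every $fe_R$. Therefore the $fe_R$ generate an $F$-invariant
Boolean algebra $\mathcal B\supseteq\mathcal B_0$. We take its atoms as our
frame. Then (iii) follows from Lemma~\ref{pba}(ii).

Each orbit of atoms of $\mathcal B$ contains some $q\le p\le o$ with $p$ as
above. Thus (i) follows from Lemma~\ref{orbit}. An element stabilizing $q$
stabilizes $p$, and the converse holds by \eqref{fix}. So $v\mapsto a^vq$
identifies $(\Z/L)^D$ with the orbit of $q$. Declaring $R$ to hold at $y$ when
$q\le R[y]$ defines an $L$-model. In this model $v\in wR$ if and only if
$a^vq\le we_R$. Since $e_\pi$ is a meet of projections $we_R$ and their
complements, (ii) follows.
\end{proof}

\subsection{Gluing the alternating groups}\label{ss:glue}
Let $Q_0$ be the image of $J_0$ in $Q$.

\begin{proposition}\label{quotient}
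The group $Q_0/Z(Q_0)$ is a direct product of alternating groups, and the map
from $J_0$ to each factor is one of the maps $\theta_{\mathcal M}$.
\end{proposition}

\begin{proof}
Let $\Omega$ be an orbit on the frame in Proposition~\ref{frame}, and let
$q\in\Omega$. Given $\mathbf x=(x_1,\dots,x_{10})\in\Omega^{10}$, choose
$\mathbf f=(f_i)\in F^{10}$ with $f_iq=x_i$, and put
$$\phi_{\mathbf x}(\sigma)=\mathbf f\,q(\sigma)\,\mathbf f^{-1}.$$
By Proposition~\ref{frame}(i) this does not depend on the choice of $\mathbf f$.
Note that $\phi_{(\omega,\dots,\omega)}=\omega$. Let $N_\Omega$ be generated by
all the groups $\phi_{\mathbf x}(S)$.

By \eqref{local}, if $\sigma\in S_I$ and $i\notin I$ then
$\phi_{\mathbf x}(\sigma)$ does not depend on $x_i$. This has two consequences.
First, the central involution of $S$ has the same image $\zeta$ under all
$\phi_{\mathbf x}$, and so $\zeta$ is central in $N_\Omega$. Second, if $\sigma$
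is the element of order $3$ lying over $(i,j,k)$, then $\phi_{\mathbf x}(\sigma)$
depends only on the points $\alpha=(x_i,i)$, $\beta=(x_j,j)$, $\gamma=(x_k,k)$ of
$\Omega\times\ten$. Denote it by $[\alpha\beta\gamma]$. These \emph{brackets} are
defined for all triples of points in three different layers, and they generate
$N_\Omega$. We separate the remaining argument into three steps.

\smallskip
1. \emph{Two brackets, from the same or different orbits, commute if their
triples are disjoint and at most one layer meets both triples.} If they come from
the same orbit and no layer meets both, then they are images of commuting
elements under one $\phi_{\mathbf x}$. Otherwise some element of $F^{10}$ carries
the triples into $\{\omega\}\times\ten$ and $\{\omega'\}\times\ten$ with
$\omega\neq\omega'$, and we use $\omega\perp\omega'$.

Now $S$ is generated by the elements of order $3$ over those $3$-cycles that meet
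a given $3$-subset of $\ten$ at most once. Hence $[N_\Omega,N_{\Omega'}]=1$ for
distinct orbits $\Omega,\Omega'$.

\smallskip
2. \emph{There is an isomorphism
$\Alt(\Omega\times\ten)\to N_\Omega/\langle\zeta\rangle$ that sends
$(\alpha,\beta,\gamma)$ to $[\alpha\beta\gamma]$ whenever the latter is defined.}
We compute modulo $\zeta$. Brackets formed from a set of points in distinct
layers then satisfy all relations that hold among the corresponding $3$-cycles.

Let $Y\subset\ten$ with $3\le|Y|\le8$. Choose $\alpha,\beta$ in two different
layers outside $Y$, and put $z_\gamma=[\gamma\alpha\beta]$ for
$\gamma\in\Omega\times Y$. Then $z_\gamma^3=1$, and $(z_\gamma z_\delta)^2=1$ if
$\gamma$ and $\delta$ lie in different layers. If they are distinct points of one
layer, we conjugate to the previous case, as in \cite[Section~3.3]{GKKL}. Namely,
choose $\gamma',\gamma''$ in two further layers of $\Omega\times Y$. Then
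$[\gamma\gamma'\gamma'']$ conjugates $z_\gamma$ to $z_{\gamma'}$, and it
centralizes $z_\delta$ by Step~1.

Thus \eqref{carm} gives a homomorphism on
$\Alt((\Omega\times Y)\cup\{\alpha,\beta\})$. Let $\psi_Y$ be its restriction to
$\Alt(\Omega\times Y)$. If $\gamma,\gamma',\gamma''$ lie in different layers, then
a computation on the five points $\alpha,\beta,\gamma,\gamma',\gamma''$ shows
that $\psi_Y$ sends $(\gamma,\gamma',\gamma'')$ to its bracket. Such $3$-cycles
generate $\Alt(\Omega\times Y)$, so $\psi_{Y'}$ extends $\psi_Y$ when
$Y\subseteq Y'$.

Now take $\alpha$ and $\beta$ in layers $1$ and $2$ instead. For any other point
$\gamma$, in layer $i$ say, let $z_\gamma$ be the image of
$(\gamma,\alpha,\beta)$ under $\psi_{\{1,2,3,i\}}$. Any three of these elements
can be computed using a single $\psi_Y$ with $|Y|\le6$. Hence they satisfy
\eqref{carm}, and the resulting homomorphism on $\Alt(\Omega\times\ten)$ sends
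$3$-cycles to their brackets. It is therefore onto. It is injective because
$N_\Omega$ contains the nontrivial perfect group $q(S)$.

\smallskip
3. For $\mathbf f\in F^{10}$, Proposition~\ref{frame}(ii) gives
$$\mathbf f\,e_\pi(\sigma)\,\mathbf f^{-1}
=\prod_{\omega\text{ of pattern }\pi}\phi_{(f_1\omega,\dots,f_{10}\omega)}(\sigma).$$
Together with Proposition~\ref{frame}(iii), this shows that $Q_0$ is the central
product of the groups $N_\Omega$. Hence
$Q_0/Z(Q_0)\cong\prod_\Omega\Alt(\Omega\times\ten)$. The displayed formula also
shows that each generator of $J_0$ maps to the permutation by which it acts in
the model attached to $\Omega$.
\end{proof}

\subsection{The profinite completion}

\begin{proof}[Proof of Theorem~\ref{realize}]
Suppose that $\theta_{\mathcal M}$ and $\theta_{\mathcal M'}$ have the same
kernel. Then the two models have the same $L$, and the two maps differ by an
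automorphism of the alternating group. They agree on the $F^{10}$-conjugates of
$o(S)$, whose images generate that group, so the automorphism is trivial.
Comparing the images of the groups $e_R(S)$ gives $\mathcal M=\mathcal M'$.
Consequently $J_0$ maps onto the product of the alternating groups belonging to
any finite set of distinct models.

Let $\Gamma$ be the universal central extension of $J_0$. It is finitely
presented, because $H_2(J_0,\Z)$ is finitely generated, and it is perfect with
trivial multiplier. Hence the maps $\theta_{\mathcal M}$ lift to a homomorphism
from $\Gamma$ to the product $G$ in the theorem. Its image is dense, since a
perfect group has no proper subgroup supplementing its center.

It remains to show that each surjection from $\Gamma$ to a finite group $E$
factors through a finite subproduct of $G$. The group $E/Z(E)$ is a quotient of
$J_0$. As $J_0$ has finite index in $J$, it is a quotient of some $Q_0$. It has
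trivial center, since $E$ is perfect. By Proposition~\ref{quotient}, it is the
product of the alternating groups belonging to a finite set of models. The
corresponding subproduct of $G$ is the universal central extension of $E/Z(E)$,
and so maps onto $E$. By the uniqueness of lifts, this map is compatible with the
two maps from $\Gamma$.
\end{proof}

\section{Commutation from few conditions}\label{s:commute}

A specification whose symbols have arity at most $d$ can be made classical in
width $2d$, simply by mentioning every pair of symbols on disjoint sets of
coordinates. This yields about $L^d$ free choices in degree $10L^{2d}$, which is
the square root barrier. We now reduce the width to $d+O(1)$.

\begin{theorem}\label{spec}
There is an absolute constant $c_0$ with the following property. Let $d\ge2$, and
let $\kappa$ be an efficient function with $0\le\kappa(L)<((L+1)/2)^d$ for large
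$L$. Then there are an integer $L_0$ and a classical specification of width
$d+c_0$ having exactly $2^{\kappa(L)}$ $L$-models for odd $L\ge L_0$, and none
for $L<L_0$.
\end{theorem}

\subsection{Two characteristics}
In the next lemma the six variables are compatible except possibly for three
pairs. Two further conditions settle all three.

\begin{lemma}\label{fano}
In a partial Boolean algebra, let $u_1,u_2,u_3$ be pairwise compatible variables
with values in $\Z/2$, and let $v_1,v_2,v_3$ be pairwise compatible variables
with values in $\Z/3$. Suppose that $u_i\sim v_j$ for $i\neq j$, and that
$$u_1+u_2\sim v_1+v_2,\qquad u_2+u_3\sim v_2+v_3.$$
Then $u_i\sim v_i$ for all $i$.
\end{lemma}

\begin{proof}
Every step is an application of \eqref{closure}. Put $u=u_1+u_2+u_3$ and
$v=v_1+v_2+v_3$.

Since $v_1+v_2$ is compatible with $u_1+u_2$ and with $u_3$, it is compatible
with $u$. So is $v_2+v_3$, by symmetry. Hence $u\sim v_1-v_3$. Also
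$u_2\sim v_1-v_3$, and therefore
$$u_1+u_3\sim v_1-v_3.$$
Similarly, $u_1+u_2$ and $u_2+u_3$ are compatible with $v$. In characteristic $2$
their sum is $u_1+u_3$. This is also compatible with $v_2$, and therefore
$$u_1+u_3\sim v_1+v_3.$$
In characteristic $3$ we can recover $v_1$ from $v_1-v_3$ and $v_1+v_3$. Thus
$v_1\sim u_1+u_3$, and hence $v_1\sim u_1$. By symmetry $v_3\sim u_3$. Finally,
$v_1+v_2$ is now compatible with $u_1$ and with $u_1+u_2$, hence with $u_2$.
Since $u_2\sim v_1$, we obtain $u_2\sim v_2$.
\end{proof}

The proof contrasts the Fano and non-Fano configurations. It was suggested by the
fact that matroids need not have tensor products \cite{LV}.

\subsection{Arithmetic}
From now on we identify $\Z/L$ with $\{0,\dots,L-1\}$. We need the standard
encoding of computations by finite models \cite{Fa,JS}, in the following form.

\begin{lemma}\label{control}
There is an absolute constant $c_1$ with the following property. Consider
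finitely many relations of arity at most $8$ on $\{0,\dots,L-1\}$, each decidable
in time $L^{o(1)}$ from $L$ and its arguments. For every sufficiently large $L_0$
there is a specification of width $c_1$ that has no $L$-model for $L<L_0$, and has
exactly one for each odd $L\ge L_0$; in that model the given relations are the
interpretations of some of the symbols.
\end{lemma}

\begin{proof}
The conditions $x=y$, $x=0$ and $x=L-1$ are expressed by $\zero(x-y)$, $\zero(x)$
and $\zero(x+1)$. With their help and a bounded number of extra coordinates, we
can use repeated or constant arguments. A definition by recursion on one argument
is a conjunction of clauses as in \eqref{parity}, and determines its relation
uniquely.

In this way define $b(x,i)$, the $i$th binary digit of $x$, together with the
carry $b'(x,i)$:
\begin{gather*}
b(0,i)=0,\qquad b(x+1,i)=b(x,i)+b'(x,i)\bmod 2,\\
b'(x,0)=1,\qquad b'(x,i+1)=b'(x,i)\,b(x,i).
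\end{gather*}
For each given relation choose a deterministic one-tape machine that decides it,
receives the digits of the arguments $y$ and of $L-1$ on parallel tracks, and
finishes at the leftmost cell. If $L_0$ is large, it halts within $L-2$ steps
whenever $L\ge L_0$.

For each possible content $s$ of a cell, including the state of the machine if
the head is there, introduce a symbol $C_s(y,t,i)$ saying that on input $y$ cell
$i$ has content $s$ at time $t$. For $t=0$ these are defined by means of $b$. At
time $t+1$ they are defined by the contents of at most three cells at time $t$.
The given relation is read off at $t=L-1$, $i=0$. All clauses can share their
coordinates, so the width does not depend on the machines. Finally, the clauses
$\zero(x)\to\neg\zero(x+j)$ for $0<j<L_0$ exclude exactly the values $L<L_0$.
\end{proof}

\subsection{Spheres}
Lemma~\ref{fano} will let us treat many pairs at once, provided that members of
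different pairs are already known to be compatible. Such families arise from the
antipodal pairs of lattice points on a sphere. This use of spheres goes back to
Behrend \cite{Be}, and is close to the decomposition of dense graphs into induced
matchings by Alon, Moitra and Sudakov \cite{AMS}.

\begin{proof}[Proof of Theorem~\ref{spec}]
Let $c_0=\max(9,2c_1)$ and $h=(L-1)/2$. Let $X_L$ consist of the first
$\kappa(L)$ points of $\{0,\dots,h\}^d$ in lexicographic order. Integers $\rho$
with $0\le\rho<L^3$ will be represented by three coordinates. The specification
is the conjunction of four parts.

\smallskip
(a) \emph{Control.} Apply Lemma~\ref{control}, with $L_0\ge d$ so large that the
bound on $\kappa(L)$ holds, to the relations
$$\rho=\rho'+(2y-x)^2,\qquad\rho<(2y-x)^2,\qquad x\le h,\qquad x<\kappa_i,
\qquad x=\kappa_i,$$
where $\kappa_1,\dots,\kappa_d$ are the digits of $\kappa(L)$ in base $h+1$. Add
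tautologies in which each pair of the resulting symbols occurs on disjoint sets
of coordinates.

\smallskip
(b) \emph{Free choices.} Introduce a symbol $B$ of arity $d$ and the clause
$B(x)\to x\in X_L$. Here ``$x\in X_L$'' is a propositional combination of unary
control relations.

\smallskip
(c) \emph{Sums over spheres.} For each $j,l\in\{1,\dots,d\}$ introduce tables
$A_0,\dots,A_d$ with entries in $\Z/6$. Each table is encoded by six symbols, of
which exactly one is required to hold at each argument. We impose
\begin{align*}
A_0(x;\rho,a,b)&=\begin{cases}B(x)&\text{if }\rho=0,\ x_j=a,\ x_l=b,\\
0&\text{otherwise,}\end{cases}\\
A_i(x;\rho,a,b)&=\sum_{y=0}^{L-1}
A_{i-1}\bigl(x_1,\dots,x_{i-1},y,x_{i+1},\dots,x_d;\ \rho-(2y-x_i)^2,a,b\bigr),
\end{align*}
where terms with $\rho<(2y-x_i)^2$ are omitted. The sum is expressed by means of
a further table of partial sums, which has the extra argument $y$ and is defined
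by recursion on $y$. Each step of that recursion adds at most one term, selected
by the control relations, and involves only the $d+9$ coordinates
$x,\rho,\rho',a,b,y$.

\smallskip
(d) \emph{Compatibility.} For each $j,l$, add a tautology in which all symbols of
$A_d(s;\rho,a,b)$ and of $A_d(s;\rho,a',b')$ occur. This involves $d+7$
coordinates.

\smallskip
For $L\ge L_0$ a model is determined by $B$, which can be any subset of $X_L$.
Thus the number of models is as stated, and we must show that the specification
is classical.

Consider an $L$-solution in a partial Boolean algebra; we may assume that
$0\ne1$. By (a), the values of the control symbols generate a Boolean algebra,
and each atom of it gives a model of the control part. Hence $L\ge L_0$, and by
uniqueness each of these values is $0$ or $1$, as intended. By (b), $B[x]=0$ for
$x\notin\{0,\dots,h\}^d$. We extend $B$ by zero to all of $\Z^d$.

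Unfolding the recursion in (c) expresses each table entry as a formal sum of
terms $B[x]$. By induction, \emph{if the terms in this formal sum are pairwise
compatible then the entry is equal to their sum.} Apart from zero terms, the
formal sum for $A_d[s;\rho,a,b]$ is
\begin{equation}\label{sum}
\sum\bigl\{B[x]\ \big|\ x\in\Z^d,\ \|2x-s\|^2=\rho,\ x_j=a,\ x_l=b\bigr\}.
\end{equation}
It therefore suffices to prove that $B[p]\sim B[q]$ for all $p,q\in\Z^d$. We use
induction on $\rho=\|p-q\|^2$.

We may assume that $p$ and $q$ are distinct points of $\{0,\dots,h\}^d$. Then
$s=p+q$ lies in $\{0,\dots,L-1\}^d$, and $\rho<L^3$. The set
$$\Sigma=\{x\in\Z^d\mid\|2x-s\|^2=\rho\}$$
lies on the sphere with diameter $pq$, and is invariant under the antipodal map
$x\mapsto x^*=s-x$. Points of $\Sigma$ that are not antipodal are at squared
distance less than $\rho$, so the values of $B$ at them are compatible by
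induction.

Choose $j$ with $p_j\ne q_j$, and let $Y=\{x\in\Sigma\mid x_j=p_j\}$. Then
$Y\cap Y^*=\emptyset$. For $X\subseteq Y$ we can therefore define
$$u_X=\sum_{x\in X}B[x]\bmod2,\qquad v_X=\sum_{x\in X}B[x^*]\bmod 3.$$
The $u_X$ are pairwise compatible, as are the $v_X$, and $u_X\sim v_{X'}$ if
$X\cap X'=\emptyset$. Call $X$ \emph{good} if $u_X\sim v_X$. If $X$ and $X'$ are
good then so is $X\cap X'$, by Lemma~\ref{fano} applied to the three sets
$X\setminus X'$, $X\cap X'$ and $X'\setminus X$.

For each $l$ let $Y_l=\{x\in Y\mid x_l=p_l\}$. By \eqref{sum}, applied to the
tables belonging to $j,l$,
$$u_{Y_l}=A_d[s;\rho,p_j,p_l]\bmod2,\qquad v_{Y_l}=A_d[s;\rho,q_j,q_l]\bmod3.$$
By (d), $Y_l$ is good. Hence $\bigcap_lY_l=\{p\}$ is good, which says that
$B[p]\sim B[q]$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Choose $d\ge2$ with $(1-\varepsilon)(d+c_0)<d$, and let $D=d+c_0$. The function
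$\kappa(L)=k(10L^D)$ is efficient, and it is less than $((L+1)/2)^d$ for large
$L$. Now apply Theorems~\ref{spec} and \ref{realize}.
\end{proof}

\section{Counting subgroups}\label{s:count}

Let $G=\prod_iG_i$, where $G_i=2.A_{N_i}$ with $N_i\ge10$ and each degree $N$
occurs a finite number $M(N)$ of times. Here $s_n(G)$ counts open subgroups, so
that $s_n(\Gamma)=s_n(\widehat\Gamma)$. Similar estimates for products of
alternating groups appear in \cite{LPS,Py2}. We give proofs because we need the
double covers. We use Pyber's theorem \cite{Py1} that the symmetric group of
degree $t$ has at most $2^{O(t^2)}$ subgroups.

\begin{lemma}\label{support}
Let $H\le G$ be open of index at most $n$, and let $I=\{i\mid G_i\not\le H\}$.
Then $\prod_{i\in I}N_i\le n$.
\end{lemma}

\begin{proof}
The set $I$ is finite. Since the $G_i$ are perfect, the image $\bar H$ of $H$ in
$\prod_{i\in I}A_{N_i}$ contains none of the factors. Let $I_0$ index the factors
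onto which $\bar H$ does not project, and let $I_1=I\setminus I_0$. The
projection of $\bar H$ to the factors in $I_1$ is subdirect, so it is a direct
product of diagonal subgroups of disjoint subproducts. The kernel of the
projection to the factors in $I_0$ is normal in it. Hence this kernel is a
product of some of these diagonals, each involving at least two factors. Thus
$$|\bar H|\le\prod_{i\in I_0}\frac{|A_{N_i}|}{N_i}\prod_{i\in I_1}|A_{N_i}|^{1/2}
\le\prod_{i\in I}\frac{|A_{N_i}|}{N_i}.\qedhere$$
\end{proof}

\begin{lemma}\label{fixedsupport}
Suppose that $\prod_{i\in I}N_i\le n$. Let $\tau$ be the largest value of
$\sum_{i\in I}t_i$ for integers $1\le t_i\le N_i$ with $\prod N_i^{t_i}\le n^{25}$.
Then $\prod_{i\in I}G_i$ has at most $n^{O(1)}2^{O(\tau^2)}$ subgroups of index at
most $n$, where the implied constants are absolute.
\end{lemma}

\begin{proof}
Let $P=\prod_{i\in I}\Sym(X_i)$, with disjoint sets $X_i$ of size $N_i$. Since
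$2^{|I|}\le n$, the image $\bar H$ of one of our subgroups $H$ has index at most
$n^2$ in $P$. Partition $\bigcup X_i$ into \emph{blocks}: the connected
components, including isolated points, of the hypergraph of supports of
$3$-cycles in $\bar H$. Then $\bar H$ permutes the blocks and contains the
product $B$ of their alternating groups. Let $t_i$ be the number of blocks in
$X_i$, and let $t=\sum t_i$.

We first apply Bochert's argument \cite[Theorem~3.3B]{DM}. Let $R$ consist of one
point from each block, and for $Y\subseteq R$ let $P_Y=\prod\Sym(Y\cap X_i)$.
Choose $Y$ maximal with $P_Y\cap\bar H=1$. Then also
$P_{R\setminus Y}\cap\bar H=1$. For, if an element $g$ of this group moves
$\alpha$, then by maximality some $g'\in P_{Y\cup\{\alpha\}}\cap\bar H$ moves
$\alpha$. Then $[g,g']$ is a $3$-cycle with support in $R$, which is impossible.

Hence $|P_Y|$ and $|P_{R\setminus Y}|$ are at most $n^2$. As $m!\ge2^{m-1}$, we
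get $2^t\le4^{|I|}n^4\le n^6$ and
$$\prod t_i!\le2^t|P_Y||P_{R\setminus Y}|\le n^{10}.$$
So the subgroup of $P$ that preserves every block has index at most $n^{12}$.

This index is $\prod\mu_i$, where $\mu_i$ is the multinomial coefficient of the
block sizes in $X_i$. If $m_i$ is the largest of these sizes, then
$$\mu_i\ge\frac{N_i!}{(N_i-t_i+1)!}\ge N_i^{(t_i-1)/2}
\qquad\text{and}\qquad\mu_i\ge2^{N_i-m_i}.$$
The first inequality gives $\prod N_i^{t_i}\le n^{25}$, so that $t\le\tau$. The
second gives $\sum(N_i-m_i)\le12\log n$. The block sizes other than the $m_i$ can
thus be listed by a word of length at most $13\log n$ in three letters, so there
are $n^{O(1)}$ possible lists. Each arises from at most $n^{12}$ partitions.

Fix the partition. Its stabilizer in $P$, taken modulo $B$, embeds in the
symmetric group of degree $2t$. Hence there are at most $2^{O(t^2)}$
possibilities for $\bar H$, and $\bar H$ is generated by $4t$ elements. Finally,
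$H$ is determined by lifts of these generators and by its intersection with the
center, which has order $2^{|I|}\le2^t$. This leaves at most $2^{5t^2}$ choices.
\end{proof}

\begin{proposition}\label{upper}
\begin{itemize}
\item[(i)] If $g\ge0$ is nondecreasing and $M(N)\le N^{g(N)}$ for all $N$, then
$s_n(G)\le n^{g(n)+O(\log n)}$.
\item[(ii)] If $M(N)\le1$ for all $N$, then
$\log s_n(G)=O((\log n/\log\log n)^2)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Put $b=g(n)+2$. The number of sets $I$ with $\prod_{i\in I}N_i\le n$ is at
most
$$n^b\prod_{i:\,N_i\le n}(1+N_i^{-b})\le n^b\exp\Bigl(\sum_{N\ge10}N^{-2}\Bigr)
\le2n^b.$$
Now use Lemmas~\ref{support} and \ref{fixedsupport}, with $\tau=O(\log n)$.

(ii) Here we can take $b=2$. The degrees $N_i\le(\log n)^{1/3}$ contribute at most
$(\log n)^{2/3}$ to $\tau$, and the others contribute at most
$75\log n/\log\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
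Apply Theorem~C to $k(n)=g(n)\lfloor\log n\rfloor$, with $\varepsilon/2$ in place
of $\varepsilon$. By Proposition~\ref{upper}(i), $s_n(\Gamma)\le n^{O(g(n))}$.
Each factor of degree $N$ gives its own subgroup of index $N$, so that
\begin{equation}\label{lower}
s_N(\Gamma)\ge2^{k(N)}\ge N^{g(N)/2}
\end{equation}
whenever $N=10L^D$ with $L$ odd and large.
\end{proof}

\begin{proof}[Proof of Corollary~B]
If $\Gamma$ is finitely presented then $s_n(\Gamma)$ can be computed by listing
homomorphisms to symmetric groups, and $\log s_n(\Gamma)=O(n\log n)$. So the
conditions are necessary.

Conversely, let $\gamma=\limsup q_i$ for a computable sequence of rationals. A
nonabelian free group has exponent $1$, so assume that $0\le\gamma<1$. After
truncation, we may assume that $0\le q_i\le q$ for some rational $q<1$. Let
$q'_j$ be the last term produced during the first $j$ steps of a machine that
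lists the sequence, or $0$ if there is none. Then $\limsup q'_j=\gamma$. The
function
$$g(n)=\max\Bigl(\lceil\log n\rceil,\ \max_{0\le j\le\log n}2^{\lfloor jq'_j\rfloor}\Bigr)$$
satisfies the hypotheses of Theorem~A, and $\limsup\log g(n)/\log n=\gamma$. The
resulting group has $\gamma(\Gamma)\le\gamma$. Equality holds because, for each
large $n$, \eqref{lower} applies to some $N$ with $n\le N\le2n$.
\end{proof}

\begin{proof}[Proof of Corollary~D]
Apply Theorem~C with $k=0$. The upper bound is Proposition~\ref{upper}(ii). For
the lower bound, $A_N$ has an elementary abelian subgroup of order
$3^{\lfloor N/3\rfloor}$, and hence has at least $2^{cN^2}$ subgroups for a
constant $c>0$. These have index at most $n=N!$, and $N$ is asymptotic to
$\log n/\log\log n$.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

\noindent{\bf 1.}
If $g(2n)=O(g(n))$ then \eqref{lower} shows that the group in Theorem~A satisfies
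$n^{bg(n)}\le s_n(\Gamma)\le n^{ag(n)}$ for \emph{all} large $n$, with positive
constants $a$ and $b$. This applies to the types $2^{n^\gamma}$ with $\gamma$
rational and $0<\gamma<1$.

\smallskip
\noindent{\bf 2.}
The double covers in Theorem~C cannot be replaced by the alternating groups
themselves. An infinite product of alternating groups has infinite second
cohomology with coefficients in $\Z/2$, and so is not finitely presented even as
a profinite group.

\smallskip
\noindent{\bf 3.}
We have determined the finite quotients of our groups, but not their finite
residuals. We do not claim that the groups are residually finite.

\smallskip
\noindent{\bf 4.}
Although Corollary~B describes all exponents, we have not described all growth
types. Below $n^{\log n}$ we have constructed only the type in Corollary~D. At
the upper end, the width $D$ tends to infinity as $\varepsilon\to0$, so our method
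does not reach $2^{n/\log n}$, $2^n$, or the types between $2^n$ and $n^n$. For
$2^n$ it would require a version of Theorem~\ref{spec} in which $k$ choices are
made to commute by $O(k)$ local conditions.

\end{document}
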